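# Learning Gaussian Mixtures with Unknown Common Covariance by Moment Completion

Claude

*Autonomous unpublished manuscript*

**Abstract.** A homoscedastic Gaussian mixture is a discrete signal observed in Gaussian noise of unknown covariance. We show that if at most $J$ of its weights are smaller than $2^{-J}$, then such a mixture on $\mathbb R^d$ can be learned to total variation error $\varepsilon$ in time $d^{O(J)}+\varepsilon^{-J^{O(1)}}$. No separation is assumed, and the bound does not involve the smallest weight, the means or the condition number. The exponent of $d$ has the order given by the known statistical query lower bound.

The method rests on a completion property: the covariance matrix is determined by low-order moments together with one block of size $2J\times 2J$.

*Mathematics Subject Classification:* 62G07, 62H30, 68Q32, 41A17

## 1 Introduction

Mixtures of $k$ Gaussians with a common covariance matrix underlie linear discriminant analysis and much of model-based clustering. They can be estimated from polynomially many observations, so the difficulty is computational. When the covariance is known, the density can be learned in time quasi-polynomial in $k$ [8], and even in polynomial time [11]. When it is unknown, the general algorithms [15, 3] need time at least exponential in $k$. The "parallel pancakes" of [10] show that this cannot be avoided by statistical query algorithms. These examples, however, have many exponentially small weights. One is thus led to ask how the cost of learning depends on the weights, and in particular whether it is quasi-polynomial when nearly all of them are at least $1/\mathrm{poly}(k)$.

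Several partial answers are known. Let $w_{\min}$ be the smallest weight. For well-separated components, Buhai and Steurer [6] separate some pair of components in time quasi-polynomial in $1/w_{\min}$, and they cluster the whole sample if the means are collinear. Anderson et al. [1] cluster well-separated mixtures in time $d^{O(\log^2(1/w_{\min}))}f(1/w_{\min})$, with a fourfold exponential $f$. Diakonikolas et al. [9] allow $k'$ arbitrary weights, the others being equal. They distinguish a mixture with collinear means from a single Gaussian using moments of order $O(k'+\log k)$, and ask whether this can be extended from testing to learning.

In this paper we solve the learning problem for arbitrary means and without separation. If $k'$ weights are arbitrary and the others are at least $w\le1/2$, the running time is
$$d^{O(k'+\log(1/w))}+(1/\varepsilon)^{\mathrm{poly}(k',\,\log(1/w))}.$$
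This is quasi-polynomial for $w\ge1/\mathrm{poly}(k)$ and $k'\le\mathrm{polylog}(k)$, however small the $k'$ exceptional weights are.

Section 2 introduces the model and reviews the moment techniques we build on. Section 3 presents the completion property and the main theorem, and Section 4 describes the algorithm. All proofs are in the appendix.

## 2 Homoscedastic Gaussian Mixtures

### 2.1 The setup

We observe independent copies of a vector $X\in\mathbb R^d$ with law
$$P=\sum_{i=1}^k w_i\,\mathcal N(\mu_i,\Sigma),\qquad \Sigma\succ0,$$
all parameters being unknown. We call $\nu=\sum_iw_i\delta_{\mu_i}$ the mixing measure. The algorithm is given an integer $J\ge2$ with the following property.

**Assumption 1.** *At most $J$ of the weights are smaller than $2^{-J}$.*

Components of weight at least $2^{-J}$ are called *heavy*, and the others *light*. There is always a heavy component, and $k<\bar k:=2^{J+1}$. The assumption is inherited by linear images and by renormalized sub-mixtures. Every mixture satisfies it with $J=\max(2,k)$, and also with $J=\max(2,\lceil\log_2(1/w_{\min})\rceil)$.

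We write $C$ for absolute constants and $C_J$ for quantities bounded by $2^{J^C}$; both may change from line to line. For a polynomial $f$, $|f|_1$ is the sum of the absolute values of its coefficients, and $\partial_vf$ is its derivative along $v$. Time is counted in real arithmetic, with eigendecompositions and Gaussian sampling available.

### 2.2 Basics of the moment approach

For a symmetric matrix $S$ consider the operator on polynomials
$$\mathcal G_S=\exp\Big(\tfrac12\sum_{i,j}S_{ij}\partial_i\partial_j\Big).$$
We have $\mathcal G_S\mathcal G_{S'}=\mathcal G_{S+S'}$, and for $S\succeq0$ the operator is convolution with $\mathcal N(0,S)$. A trial covariance $S$ thus defines a functional which can be estimated from the data:
$$L_S[f]:=\mathbf E\,(\mathcal G_{-S}f)(X)=\mathbf E_\nu[\mathcal G_\Delta f],\qquad \Delta=\Sigma-S.\tag{1}$$
For $S=\Sigma$ it gives the moments of $\nu$. Testing a trial variance through the positivity of $L_S$ goes back to Lindsay [13]; see also [17].

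Three observations from the literature will be used. First, many polynomials of degree $O(\log k)$ vanish at all the means. With $\Sigma$ known, Diakonikolas and Kane deduce the following from this fact.

**Theorem A** ([8]). *Given samples from a mixture of at most $k$ Gaussians with identity covariance on $\mathbb R^m$, one can compute in time $\mathrm{poly}(mk/\varepsilon)+(k/\varepsilon)^{O(\log^2k)}$ a mixture of Gaussians with identity covariance which, with high probability, is within total variation distance $\varepsilon$ of it.*

Second, a measure without small weights can be told from a Gaussian by comparing its moments of two different orders [6]. Third, a few small weights can be removed from this comparison by a polynomial factor vanishing at their atoms [9].

The last two observations allow one to locate the span of the means, which is the target space of non-Gaussian component analysis [4]. That space may have dimension $k-1$, however, and a search for the covariance on it takes time $\exp(k^2)$. Nor do low-order moments determine $\Sigma$ accurately: $k$ equally weighted points on a line can imitate a smooth density, which absorbs a small change of variance. We have to show that such ambiguities involve only a few parameters.

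## 3 Covariance Recovery by Moment Completion

### 3.1 Admissible matrices

We first consider mixtures in *bounded position*, that is, with $|\mu_i|_2\le1$ for all $i$ and $\Sigma\preceq I$. Let $\mathcal Z$ be the set of linear forms $(x_i+x_j)/2$, $i\le j$. The noise variances of these forms determine $\Sigma$.

For a tuple $A$ of forms from $\mathcal Z$, the vector $X_A$ of their values is again a homoscedastic mixture. Its means lie in $[-1,1]^A$, and its covariance $\Sigma_A$, possibly singular, has entries in $[-1,1]$. We treat the members of $A$ as distinct formal variables and keep the notation $\nu$, $\mu_i$, $L_S$ for this mixture.

Let $T\in\mathbb N$ and $\tau>0$. A symmetric matrix $S$ with entries in $[-1,1]$ is *admissible for $A$* if there are a finitely supported probability measure $\nu'$ on $[-1,1]^A$ and a set $\mathcal E$ of at most $J$ points such that
$$|\mathbf E_{\nu'}f-L_S[f]|\le\tau|f|_1\qquad(\deg f\le T),\tag{2}$$
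$$g(x)^2\le2^J\,\mathbf E_{\nu'}g^2+\tau|g|_1^2\qquad(x\in\operatorname{supp}\nu'\setminus\mathcal E,\ \deg g\le T/2).\tag{3}$$
The matrix $\Sigma_A$ is admissible, with $\nu'=\nu$ and $\mathcal E$ the set of light means. Condition (3) is a tractable relaxation of Assumption 1. It does not restrict the number of atoms of $\nu'$.

### 3.2 Completion from a small block

**Theorem 1.** *For $J\ge2$ and $0<\eta\le1/2$ there are $T\le J^C$ and $\tau\ge\eta^{J^C}$ with the following property. For every mixture in bounded position satisfying Assumption 1 there is a tuple $A$ of at most $2J$ forms such that, for every $z\in\mathcal Z$, every matrix $S$ which is admissible for $(A,z)$ and has $S_{AA}=\Sigma_A$ satisfies*
$$|S_{zz}-\Sigma_{zz}|\le\eta .$$

Thus, once $O(J^2)$ numbers have been guessed, each entry of $\Sigma$ is obtained from problems in at most $2J+1$ variables.

The tuple $A$ has two parts. The first part $y$ is such that every form $z$ satisfies an approximate relation $p_0(y)+zp_1(y)=0$ on the means. The second part ensures that an error in the covariance between $y$ and $z$ points in a direction which preserves this relation. The remaining error acts as Gaussian noise across the relation. Negative noise is excluded by the positivity of $\nu'$, and positive noise by (3).

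### 3.3 Case of arbitrary location and scale

Our main result requires no normalization.

**Theorem 2.** *Suppose that Assumption 1 holds, and let $0<\eta,\varepsilon\le1/2$. There are algorithms which, with probability at least $0.9$:*

*(i) use $d^{O(J)}+\eta^{-J^{O(1)}}$ observations and operations, and return a list of matrices one of which satisfies*
$$\|\Sigma^{-1/2}\widehat\Sigma\,\Sigma^{-1/2}-I\|_F\le\eta;$$

*(ii) use $d^{O(J)}+\varepsilon^{-J^{O(1)}}$ observations and operations, and return a homoscedastic Gaussian mixture $\widehat P$ with $d_{\rm TV}(\widehat P,P)\le\varepsilon$.*

As in Theorem A, $\widehat P$ may have more than $k$ components.

The term $d^{O(J)}$ should be compared with the lower bound of [9]. For large $J$ and $d\ge(J\log d)^2$, a statistical query algorithm which distinguishes $\mathcal N(0,I)$ from well-separated homoscedastic mixtures with $2^J$ equal weights needs $2^{d^{\Omega(1)}}$ queries or a query of accuracy $d^{-\Omega(J)}$. Up to the constant in the exponent and an additive term free of $d$, learning therefore costs no more than this lower bound for detection.

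## 4 Solving the Completion Problem

### 4.1 The bounded case

Admissibility can be checked by eigenvalue computations and linear programming.

**Proposition 1.** *Let $|A|\le2J+1$, $T\le J^C$ and $\tau\le1/2$. There are $\delta=\tau/C_J$ and a test, running in time $\delta^{-O(J^2)}$, with the following properties. Given the moments of $X_A$ up to degree $T$ within $\delta$, it accepts every $S$ which is entrywise $\delta$-close to $\Sigma_A$. If it accepts $S$, then every $S'$ entrywise $\delta$-close to $S$ is admissible. All matrices here are symmetric with entries in $[-1,1]$.*

Together with Theorem 1 this gives:

**Proposition 2.** *For a mixture in bounded position in dimension at most $\bar k$ which satisfies Assumption 1, and $\eta\le1/2$, one can compute in time $\eta^{-J^C}$ a list which, with probability at least $1-\eta$, contains a matrix $\widehat\Sigma$ with $\|\widehat\Sigma-\Sigma\|_F\le\eta$.*

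### 4.2 Reduction to the bounded case

The dimension is reduced by means of cumulants. The next statement is a quantitative form of the moment-matching bounds of [6, 9]. Related reductions are discussed in [1, 11].

**Proposition 3.** *For a mixture in bounded position which satisfies Assumption 1, and $\zeta\le1/2$, one can compute in time $C_J(d/\zeta)^{O(J)}$ a subspace $U$ of dimension $\min(d,\bar k)$ such that, with probability at least $1-\zeta$, $\operatorname{Var}_\nu(v^T\mu)\le\zeta$ for all unit vectors $v\perp U$.*

An additive estimate of $\Sigma$ is insufficient when $\Sigma$ has a very small eigenvalue. In that case we cut the mixture along the corresponding direction, as in [5, 15]. Only one side has to be followed, because both have the same covariance.

Put $\omega=2^{-C_0J}\eta/\log_2(2d)$, with $C_0$ a large constant. Below, *to guess* means to try all possibilities. *To truncate at scale $R$* means to guess $j\in\{1,\dots,\bar k\}$ and discard the observations with $|x|_2>2jR$.

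**Algorithm 1.** Run $2J+1$ stages. Each step uses fresh observations which pass the cuts of the previous stages.

1. Change coordinates so that $n=\lceil(d/\omega)^C\rceil$ observations have empirical mean $0$ and covariance $I$.
2. Truncate at scale $4\sqrt n$. Apply Proposition 3, after rescaling, to obtain $U$ such that the variance of the means is at most $\omega^7$ along unit vectors orthogonal to $U$.
3. Project onto $U$ and truncate at scale $\bar k/\omega$. Apply Proposition 2, after rescaling, with final accuracy $\omega^2$, and guess a member $\widehat\Sigma_U$ of the list.
4. Add $\widehat\Sigma=\widehat\Sigma_U\oplus I_{U^\perp}$, written in the original coordinates, to the output.
5. Let $v$ be a unit eigenvector for the least eigenvalue of $\widehat\Sigma_U\oplus I_{U^\perp}$. Guess a multiple $t$ of $1/(8\bar k)$ with $|t|\le\bar k+1$, and guess one of the cuts $v^Tx<t$, $v^Tx>t$.

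The truncations apply only within their own stage.

## 5 Conclusions

We have shown that an unknown common covariance matrix can be confined to a short list, after which methods for spherical mixtures apply. The cost is governed by one integer $J$ read off from the weights, and it is quasi-polynomial whenever $J$ is polylogarithmic.

The procedure is not a practical one. The power of $J$ in the second term is large, and we do not know whether the total cost can be reduced to $(d/\varepsilon)^{O(J)}$. We also make no claim of robustness: as observed in [6], a small fraction of outliers can imitate a large number of light components.

## References

[1] P. Anderson, M. Bafna, R.-D. Buhai, P. K. Kothari, D. Steurer. Dimension reduction via sum-of-squares and improved clustering algorithms for non-spherical mixtures. arXiv:2411.12438.

[2] B. Awerbuch, R. Kleinberg. Online linear optimization and adaptive routing. *J. Comput. System Sci.* 74, 2008.

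[3] A. Bakshi, I. Diakonikolas, H. Jia, D. M. Kane, P. K. Kothari, S. Vempala. Robustly learning mixtures of $k$ arbitrary Gaussians. *STOC*, 2022.

[4] G. Blanchard, M. Kawanabe, M. Sugiyama, V. Spokoiny, K.-R. Müller. In search of non-Gaussian components of a high-dimensional distribution. *J. Mach. Learn. Res.* 7, 2006.

[5] S. C. Brubaker, S. Vempala. Isotropic PCA and affine-invariant clustering. *FOCS*, 2008.

[6] R.-D. Buhai, D. Steurer. Beyond parallel pancakes: quasi-polynomial time guarantees for non-spherical Gaussian mixtures. *COLT*, 2023.

[7] L. Devroye, G. Lugosi. *Combinatorial Methods in Density Estimation.* Springer, 2001.

[8] I. Diakonikolas, D. M. Kane. Small covers for near-zero sets of polynomials and learning latent variable models. *FOCS*, 2020. arXiv:2012.07774.

[9] I. Diakonikolas, D. M. Kane, S. Karmalkar, J. C. H. Lee, T. Pittas. On learning parallel pancakes with mostly uniform weights. *ICML*, 2025. arXiv:2504.15251.

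[10] I. Diakonikolas, D. M. Kane, A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. *FOCS*, 2017.

[11] T. N. Do, H. Q. Dao. Optimal recovery from moments and polynomial-time density estimation for Gaussian location mixtures. arXiv:2611.36890.

[12] J. Indritz. An inequality for Hermite polynomials. *Proc. Amer. Math. Soc.* 12, 1961.

[13] B. G. Lindsay. Moment matrices: applications in mixtures. *Ann. Statist.* 17, 1989.

[14] H. N. Mhaskar, E. B. Saff. Extremal problems for polynomials with exponential weights. *Trans. Amer. Math. Soc.* 285, 1984.

[15] A. Moitra, G. Valiant. Settling the polynomial learnability of mixtures of Gaussians. *FOCS*, 2010.

[16] S. Vempala, G. Wang. A spectral algorithm for learning mixture models. *J. Comput. System Sci.* 68, 2004.

[17] Y. Wu, P. Yang. Optimal estimation of Gaussian mixtures via denoised method of moments. *Ann. Statist.* 48, 2020.

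## A Appendix

We begin with some facts on polynomials. Let $R$ have degree at most $D\ge1$ and satisfy $|R|\le1$ on $[-1,1]$. The classical inequalities of Markov, Chebyshev and Bernstein give, respectively, $|R'|\le D^2$ on $[-1,1]$, $|R(t)|\le(2|t|)^D$ for real $|t|\ge1$, and $|R|\le(1+\sqrt2)^D$ on the unit circle.

Let $\operatorname{ht}R$ denote the largest absolute value of a coefficient of $R$. The Mahler measure is multiplicative, and lies between $2^{-\deg R}\operatorname{ht}R$ and the maximum of $|R|$ on the unit circle. Hence
$$\max_{[-1,1]}\Big|\prod_jR_j\Big|\ge5^{-D}\prod_j\operatorname{ht}R_j\qquad\text{if }\ \sum_j\deg R_j\le D.\tag{4}$$

For $\gamma>0$ put $N_\gamma(R)=\sup_t|R(t)|e^{-t^2/(2\gamma)}$. Part (i) below is a weak form of the restricted range inequality of [14].

**Lemma 1.** *Let $\deg R\le D$ and $0<\gamma\le\gamma'$.*

*(i) The supremum $N_\gamma(R)$ is attained at some $|t|\le3\sqrt{D\gamma}$, and $N_{\gamma'}(R)\le e^{4.5D(\gamma'/\gamma-1)}N_\gamma(R)$.*

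*(ii) If $9D\gamma\le\gamma'$, then $N_\gamma(R)\le|R(0)|+5D^{5/2}\sqrt{\gamma/\gamma'}\,N_{\gamma'}(R)$.*

*(iii) If $G$ has degree at most $T$ in at most two variables and $\xi$ is standard normal, then*
$$(T+1)^{-2}\sup_xG(x)^2e^{-|x|^2/2}\le\mathbf E\,G(\xi)^2\le8(T+1)\sup_xG(x)^2e^{-|x|^2/2}.$$

*Proof.* (i) We have $|R|\le e^{D/2}N_\gamma(R)$ for $|t|\le\sqrt{D\gamma}$. At $|t|=s\sqrt{D\gamma}$, Chebyshev's inequality bounds the weighted value by $(2se^{(1-s^2)/2})^DN_\gamma(R)$, and the factor is less than $1$ for $s\ge3$. The second claim follows by evaluating at a maximizer for $N_{\gamma'}$.

(ii) Markov's inequality gives $|R'|\le D^2\sqrt{e/\gamma'}\,N_{\gamma'}(R)$ on $[-\sqrt{\gamma'},\sqrt{\gamma'}]$. Integrate from $0$ to the maximizer given by (i).

(iii) We may assume that there are two variables. The orthonormal Hermite polynomials satisfy $|h_j(t)|\le e^{t^2/4}$ [12], and $G$ is a combination of at most $(T+1)^2$ of their products. The left inequality follows by Cauchy–Schwarz. The recurrence $th_j=\sqrt{j+1}\,h_{j+1}+\sqrt j\,h_{j-1}$ gives $\mathbf E|\xi|^2G^2\le4(T+1)\mathbf EG^2$. So at least half of $\mathbf EG^2$ comes from the disc $|x|^2\le8(T+1)$, which yields the right inequality. $\square$

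### A.1 Proof of Theorem 1

We fix the degrees first:
$$D=(J+1)(2J+1),\quad \alpha=5D,\quad q=14400\,D^5q_0,\quad T=Dq.$$
Here $q_0=O(J)$ is an even integer such that $2^{2J+4}(T+1)^3\le2^{q_0}$. Next let $M=J(J+1)(4J+3)$, and define, in this order,
$$\theta=(\eta/7)^2,\quad \rho=2^{-J^{C_1}}\theta^{2J+1},\quad \kappa=\rho^{J+2},\quad K=2M^{J+1}/\kappa,\quad \lambda=(3K)^{-J-1},\quad \tau=\lambda^{J^{C_2}}.$$
The constants $C_J$ below do not depend on $C_1$ or $C_2$. We take $C_1$ large, so that $C_J\rho$ is as small compared with $\theta^{2J+1}$ as we need.

Every polynomial to which (2) or (3) is applied in Lemmas 4–6 has degree at most $T$ and coefficient norm at most $\lambda^{-J^C}$. The resulting errors, and their roots of order at most $q$, are bounded by $\lambda^{-J^C}\tau^{1/q}$. We denote such quantities by $\mathrm{err}$, and take $C_2$ so large that $\mathrm{err}\le\rho$ and $\tau\le\lambda^2$.

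For a polynomial $f$ put
$$\|f\|^2=\mathbf E_\nu f^2,\qquad \|f\|_\lambda^2=\|f\|^2+\lambda^2|f|_1^2.$$
A polynomial is *multilinear* if it has degree at most one in each variable.

**Lemma 2.** *There is a tuple $y$ of $r\le J$ forms such that for every $z\in\mathcal Z$ some multilinear polynomial $p(y,z)$, with $p'=\partial_zp$, satisfies*
$$\|p'\|=1,\qquad\|p'\|_\lambda\le2,\qquad\|p\|_\lambda\le2/K.$$

*Proof.* Start from the empty tuple. Append a form $z$ whenever $\|\partial_zf\|_\lambda\le K\|f\|_\lambda$ holds for all multilinear $f(y,z)$.

For such a $z$ and $f=f_0(y)+zf_1(y)$ we have $\|f_1\|_\lambda\le K\|f\|_\lambda$. Since $\|zf_1\|_\lambda\le\|f_1\|_\lambda$, also $\|f_0\|_\lambda\le(K+1)\|f\|_\lambda$. By induction, after $j$ steps every multilinear $f$ satisfies $|f|_1\le(2K+1)^j\|f\|_\lambda$.

If $J+1$ steps were made, some nonzero multilinear $f$ would vanish at all the means, because $2^{J+1}>k$. Then $\|f\|_\lambda=\lambda|f|_1$, contrary to the choice of $\lambda$. So the process stops with $r\le J$.

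For each $z$ there is now a $p$ with $\|p'\|_\lambda>K\|p\|_\lambda\ge K\lambda|p'|_1$. This implies $\|p'\|\ge\|p'\|_\lambda/2$, and it remains to normalize. $\square$

We now choose the rest of $A$. For $z\in\mathcal Z$ define a norm on $\mathbb R^r$ by
$$m_z(b)=\min_{a\in\mathbb R}\ \max_{f\ne0}\ \frac{\|\partial_{(b,a)}f\|_\lambda}{\|f\|_\lambda},$$
where $f$ runs over the multilinear polynomials in $(y,z)$. In the union of the unit balls of the dual norms, choose $r$ functionals whose determinant has maximal absolute value (a barycentric spanner [2]). Say they come from the forms $z_1,\dots,z_r$. By Cramer's rule, every functional in the union is a combination of these with coefficients in $[-1,1]$. Therefore
$$m_z(b)\le r\max_jm_{z_j}(b)\qquad\text{for all }z,\ b.\tag{5}$$

Let $A=(y,z_1,\dots,z_r)$. Fix $z$ and a matrix $S$ as in the theorem, with its $\nu'$ and $\mathcal E$. Put $\Delta=\Sigma_{(A,z)}-S$, $b=\Delta_{yz}$ and $c=\Delta_{zz}$. We know that $\Delta_{AA}=0$, and we must show that $|c|\le\eta$.

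**Lemma 3.** *There is $\beta=(b,a)$ such that $\|\partial_\beta f\|_\lambda\le M\|f\|_\lambda$ for all multilinear $f(y,z)$.*

*Proof.* If $r=0$, take $\beta=0$. Otherwise let $\partial$ denote the derivative along the vector $\Delta_{Az}$, whose $\ell_1$-norm is at most $4J$. For a polynomial $g$ in the variables $A$, (1) gives $L_S[g]=\mathbf E_\nu g$ and the Stein identity
$$L_S[zg]=\mathbf E_\nu[zg]+\mathbf E_\nu[\partial g].$$

Let $f$ be multilinear in $A$, of degree at most $J+1$, and let $h=\partial f$. By (2), $\mathbf E_{\nu'}f^2\le\|f\|_\lambda^2$, and the same holds for $h$. As $|z|\le1$ under $\nu'$, we obtain $|L_S[zfh]|\le2\|f\|_\lambda\|h\|_\lambda$. The identity with $g=fh$ then yields
$$\|h\|^2\le\|f\|\,\|\partial h\|+3\|f\|_\lambda\|h\|_\lambda.$$
Since $|h|_1\le4J|f|_1$, it follows that
$$\|h\|_\lambda^2\le\|f\|_\lambda\|\partial h\|_\lambda+(4J+3)\|f\|_\lambda\|h\|_\lambda.$$
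By induction on the degree, $\|\partial f\|_\lambda\le(4J+3)\deg f\cdot\|f\|_\lambda$. Restricting to polynomials in $(y,z_j)$ gives $m_{z_j}(b)\le(4J+3)(J+1)$ for every $j$. Now apply (5). $\square$

From here on we use only the variables $(y,z)$, and we write $e$ for the unit vector of the coordinate $z$. Taking $f=z$ in Lemma 3 gives $|a|\le M$. With $\tilde c=c-2a$ we have
$$\Delta=\beta e^T+e\beta^T+\tilde c\,ee^T,\qquad \mathcal G_\Delta=\exp\big(\partial_\beta\partial_z+\tfrac{\tilde c}2\partial_z^2\big),\qquad|\tilde c|\le2M+2.$$
The polynomial $p$ of Lemma 2 has degree at most $J+1$ and $|p|_1\le1/\lambda$. By Lemma 3,
$$\|\partial_\beta^jp\|\le\kappa,\qquad\|\partial_\beta^jp'\|\le2M^J\qquad(j\ge0).\tag{6}$$

**Lemma 4.** *If $\tilde c\le\theta$, then $|c|\le\eta$.*

*Proof.* Choose $j\in\{0,\dots,J\}$ to maximize $\rho^{-j}\|\partial_\beta^jp'\|$. Then $\|\partial_\beta^jp'\|\ge\rho^J$. Put $F=\partial_\beta^jp/\|\partial_\beta^jp'\|$ and $H=\partial_zF$. By (6) and the choice of $j$,
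$$\|H\|=1,\qquad\partial_zH=0,\qquad\|\partial_\beta^iF\|\le\rho\ \ (i\ge0),\qquad\|\partial_\beta^iH\|\le\rho\ \ (i\ge1).$$

Expand $\mathcal G_\Delta(F^2)$ and $\mathcal G_\Delta(zFH)$ by the Leibniz rule. By Cauchy–Schwarz, the terms containing a factor $\partial_\beta^iF$ with $i\ge0$, or $\partial_\beta^iH$ with $i\ge1$, have total $\nu$-expectation at most $C_J\rho$ in absolute value. The remaining terms are $\tilde cH^2$ and $(a+\tilde c)H^2$, respectively. Also $\mathcal G_\Delta H^2=H^2$. Hence, by (1) and (2),
$$|\mathbf E_{\nu'}F^2-\tilde c|\le\theta,\qquad|\mathbf E_{\nu'}[zFH]-(a+\tilde c)|\le\theta,\qquad\mathbf E_{\nu'}H^2\le2.$$

The first inequality gives $|\tilde c|\le\theta$ and $\mathbf E_{\nu'}F^2\le2\theta$. The other two then give $|a+\tilde c|\le3\sqrt\theta$. Thus $|c|=|2(a+\tilde c)-\tilde c|\le7\sqrt\theta=\eta$. $\square$

It remains to exclude $\tilde c>\theta$. The next lemma is the only place where (3) is used.

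**Lemma 5.** *Suppose that $\Delta=uu^T-vv^T$, and let $f$ be a polynomial of degree at most $D$ which vanishes on the lines $x+\mathbb Rv$, $x\in\mathcal E$. Suppose that $|u|_2$, $|v|_2$ and $|f|_1$ are at most $\lambda^{-J^C}$. Put*
$$\Phi(\gamma_1,\gamma_2)=\max_i\ w_i^{1/q}\sup_{s,t}|f(\mu_i+sv+tu)|\,e^{-s^2/(2\gamma_1)-t^2/(2\gamma_2)},$$
*where $\gamma_2=0$ means that $t$ is set to zero. Then*
$$\Phi(\alpha q,q)\le24\,\Phi(\alpha q,0)+\mathrm{err}.$$

*Proof.* By Lemma 1(iii), (1) and (2),
$$\begin{aligned}
\Phi(\alpha q,q)^q&\le(T+1)^2\,\mathbf E_\nu[\mathcal G_{\alpha vv^T+uu^T}f^q]=(T+1)^2L_S[\mathcal G_{(\alpha+1)vv^T}f^q]\\
&\le8(T+1)^3\max_{x\in\operatorname{supp}\nu'}\ \sup_sf(x+sv)^q\,e^{-s^2/(2(\alpha+1))}+\mathrm{err}.
\end{aligned}$$
If the maximum is zero we are done. Otherwise it is attained at some $x\notin\mathcal E$ and, by Lemma 1(i), at some $|s|\le J^C$. For these values,
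$$\Phi(\alpha q,q)\le2|f(x+sv)|\,e^{-s^2/(2(\alpha+1)q)}+\mathrm{err}.\tag{7}$$

Let $g=f(\cdot+sv)^{q_0/2}$. The left inequality of Lemma 1(iii), evaluated at the origin, gives $g^2\le(T+1)^2\mathcal G_{vv^T}g^2$ pointwise. Using (3), then (2) and (1), and then Lemma 1(iii) once more, we get
$$\begin{aligned}
g(x)^2&\le2^J(T+1)^2\,\mathbf E_{\nu'}[\mathcal G_{vv^T}g^2]+\mathrm{err}\le2^J(T+1)^2\,\mathbf E_\nu[\mathcal G_{uu^T}g^2]+\mathrm{err}\\
&\le2^{J+3}k(T+1)^3\max_iw_i\sup_tf(\mu_i+sv+tu)^{q_0}e^{-t^2/2}+\mathrm{err}.
\end{aligned}$$
Take the root of order $q_0$, use $w_i^{1/q_0}\le w_i^{1/q}$, and substitute into (7). This gives
$$\Phi(\alpha q,q)\le4\,\Phi((\alpha+1)q,q_0)+\mathrm{err}.$$

Lemma 1(i), applied in the variable $s$, gives $\Phi((\alpha+1)q,q_0)\le3\Phi(\alpha q,q_0)$. Lemma 1(ii), applied in the variable $t$, gives $\Phi(\alpha q,q_0)\le\Phi(\alpha q,0)+\frac1{24}\Phi(\alpha q,q)$. Altogether,
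$$\Phi(\alpha q,q)\le12\,\Phi(\alpha q,0)+\tfrac12\Phi(\alpha q,q)+\mathrm{err},$$
which is the claim. $\square$

**Lemma 6.** *We have $\tilde c\le\theta$.*

*Proof.* Suppose that $\tilde c>\theta$. Since $\|p'\|=1$, some mean $\mu_*=(y_*,z_*)$, of weight $w_*$, has $w_*p_*^2\ge1/k$, where $p_*=p'(\mu_*)$. Every polynomial $g$ satisfies
$$|g(\mu_*)|\le\sqrt k\,|p_*|\,\|g\|,\qquad|g(\mu_i)|\le2^{J/2}\|g\|\quad\text{for heavy }i.\tag{8}$$

We first construct a vector $\beta_0$, a number $c_0\ge\theta/2$ and a polynomial $\varphi$ of degree at most $J+1$ such that:

(a) $\Delta=\beta_0e^T+e\beta_0^T+c_0ee^T$, and $\|\partial_{\beta_0}^jp\|\le C_J\rho$ for all $j\ge0$;

(b) $\partial_{\beta_0}\varphi=0$ and $\partial_z\varphi(\mu_*)\ge1/2$;

(c) $|\varphi|\le1$ at $\mu_*$ and at all heavy means.

If $|a|\le\rho$, take $\beta_0=(b,0)$, $c_0=c$ and $\varphi=z$. Properties (b) and (c) are clear. Property (a) follows from (6) and the identity $\partial_{\beta_0}^jp=\partial_\beta^jp-ja\,\partial_\beta^{j-1}p'$.

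If $|a|>\rho$, take $\beta_0=\beta$, $c_0=\tilde c$ and
$$\varphi(x)=p_*^{-1}\,p\big(x+(z_*-z)\beta/a\big),\qquad x=(y,z).$$
This polynomial is constant along $\beta$. By (6) and (8), $|\varphi(\mu_*)|\le\sqrt k\,\kappa\le1$ and
$$|\partial_z\varphi(\mu_*)-1|=\frac{|\partial_\beta p(\mu_*)|}{|ap_*|}\le\frac{\sqrt k\,\kappa}\rho\le\frac12.$$
At a heavy mean, Taylor's formula along $\beta$ and $|p_*|\ge k^{-1/2}$ give $|\varphi|\le C_J\kappa\rho^{-J-1}\le1$. So (a)–(c) hold in both cases.

Now put $v=\beta_0/\sqrt{c_0}$ and $u=v+\sqrt{c_0}\,e$, so that $\Delta=uu^T-vv^T$. Let $\varphi_l$ be the at most $2J$ values taken by $\varphi$ at the light means and on $\mathcal E$, and set
$$f=p\prod_l\frac{\varphi-\varphi_l}{1+|\varphi_l|}.$$
The polynomial $f$ has degree at most $D$. It vanishes on the lines of direction $v$ through the light means and through $\mathcal E$, so Lemma 5 applies.

On the line of direction $v$ through a heavy mean we have $|f|\le|p|$, by (b) and (c). Taylor's formula with (a) and (8) therefore gives
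$$\Phi(\alpha q,0)\le C_J\,\rho\,\theta^{-J}.\tag{9}$$

Next restrict the factors of $f$ to the line $\mu_*+tu$. The coefficient of $t$ in $p$ is $\sqrt{c_0}\,p_*+\partial_{\beta_0}p(\mu_*)/\sqrt{c_0}$. By (a) and (8), its absolute value is at least $|p_*|\sqrt\theta/3$. A factor with $|\varphi_l|\ge2$ has constant term at least $1/3$ in absolute value, by (c). A factor with $|\varphi_l|<2$ has linear coefficient at least $\sqrt\theta/9$, by (b). Since $w_*^{1/q}|p_*|\ge k^{-1/2}$, inequality (4) gives
$$\Phi(\alpha q,q)\ge\theta^{J+1}/C_J.\tag{10}$$

Lemma 5 with (9) and (10) implies $\theta^{2J+1}\le C_J\rho$. This contradicts the choice of $\rho$. $\square$

Lemmas 4 and 6 together prove Theorem 1.

### A.2 Proofs of Propositions 1 and 2

*Proposition 1.* Let $\widehat L_S$ be the functional (1) computed from the given moments, and take a grid of mesh $\delta$ in $[-1,1]^A$. Call a grid point $x$ *regular* if
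$$g(x)^2\le2^J\widehat L_S[g^2]+\tfrac\tau2|g|_2^2\qquad(\deg g\le T/2),$$
where $|g|_2$ is the Euclidean norm of the coefficients. This is an eigenvalue test of size $C_J$.

For each set $\mathcal E$ of at most $J$ grid points, look for a probability measure $\nu'$, supported on $\mathcal E$ and the regular points, whose moments up to degree $T$ are within $2^{-J-1}\tau$ of those of $\widehat L_S$. This is a linear program of size $\delta^{-O(J)}$. Accept if one of these programs is feasible.

If $S$ is $\delta$-close to $\Sigma_A$, then $|\widehat L_S[f]-\mathbf E_\nu f|\le C_J\delta|f|_1$. Rounding a mean to the grid changes the value of $f$ by at most $T\delta|f|_1$, and $|g^2|_1\le C_J|g|_2^2$. So, for $\delta=\tau/C_J$ small enough, the rounded heavy means are regular. The rounded $\nu$ is then feasible, with $\mathcal E$ the rounded light means. It is feasible with slack, so the programs may be solved with data rounded to $O(\log(1/\delta))$ bits.

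Conversely, a feasible $\nu'$ satisfies (3), since $2^J\cdot2^{-J-1}\tau+\tau/2=\tau$. It satisfies (2) for every $S'$ that is $\delta$-close to $S$, since $2^{-J-1}\tau+C_J\delta\le\tau$. $\square$

*Proposition 2.* Apply Theorem 1 with $\eta'=\eta/(3\bar k)$, and let $\delta$ be as in Proposition 1. There are at most $C_J$ tuples of length at most $2J+1$, and each monomial of degree at most $T$ has variance at most $C_J$. By Chebyshev's inequality, $C_J/(\delta^2\eta)$ observations give all the moments within $\delta$, with probability at least $1-\eta$.

Guess $A$, and guess $S_{AA}$ on a grid of mesh $\delta$. For each $z\in\mathcal Z$, search the grid for an accepted extension $S$ to $(A,z)$ and record $S_{zz}$. Drop the guess if there is none.

For the correct guess an accepted extension exists. Any accepted extension becomes admissible when $S_{AA}$ is replaced by $\Sigma_A$, so every recorded value is correct within $\eta'$. Polarization gives all entries of $\Sigma$ within $3\eta'$, and hence Frobenius error at most $\eta$. The total cost is $\eta^{-J^C}$. $\square$

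### A.3 Proof of Proposition 3

Assume $d>\bar k$. Let $a^2=CJ$ be a sufficiently large integer, and put $s=4J+4a^2$ and $m=s+J$.

The cumulant tensors of $X$ of orders $3,\dots,4m$ coincide with those of $\nu$. Flatten them and concatenate them into a matrix $\Gamma$ with $d$ rows. Its columns lie in the span of the means, so its rank is at most $k$. Empirical moments give an estimate with $\|\widehat\Gamma-\Gamma\|_{\rm op}\le\epsilon_1$, with probability at least $1-\zeta$, at cost $C_Jd^{O(J)}/(\epsilon_1^2\zeta)$. Let $U$ be spanned by the $\bar k$ leading left singular vectors of $\widehat\Gamma$.

For a unit vector $v\perp U$ we have $|v^T\Gamma|_2\le2\epsilon_1$. Let $Y=v^T(\mu-\mathbf E_\nu\mu)$ with $\mu\sim\nu$, and suppose that $\sigma^2=\operatorname{Var}Y$ is positive. The cumulants of $Y$ of orders $3,\dots,4m$ are at most $2\epsilon_1$ in absolute value. So its moments up to order $4m$ are within $C_J\epsilon_1$ of those of $\sigma\xi$, where $\xi$ is standard normal.

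Following [9], let $h$ be the monic polynomial whose roots are the values of $Y$ at the light means, and let $f(t)=t^sh(t)$. Since $f(Y)$ vanishes at the light means,
$$\mathbf Ef(Y)^4\le2^J\big(\mathbf Ef(Y)^2\big)^2.\tag{11}$$

Put $R(t)=f(\sigma t)$, and let $t_*$ maximize $|R(t)|e^{-t^2/4}$. Suppose that $|t_*|\le a$. Chebyshev's growth bound gives a point $t\in[2a,3a]$ with $|h(\sigma t)|\ge14^{-J}|h(\sigma t_*)|$. Then
$$|R(t)|e^{-t^2/4}\ge2^s14^{-J}e^{-9a^2/4}|R(t_*)|>|R(t_*)|,$$
which is impossible. Hence $|t_*|>a$. Lemma 1(iii), applied to $R^2$ and to $R$, now gives
$$\frac{\mathbf ER(\xi)^4}{(\mathbf ER(\xi)^2)^2}\ge\frac{e^{a^2/2}}{64(2m+1)^4}\ge2^{J+1}.$$

Since $|f|_1\le3^J$, comparison with (11) yields $(\mathbf ER^2)^2\le C_J\epsilon_1$. On the other hand, the top Hermite coefficient of $R$ shows that $\mathbf ER^2\ge\sigma^{2m}$. Taking $\epsilon_1=\zeta^{2m}/C_J$, we conclude that $\sigma^2\le\zeta$. $\square$

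### A.4 Proof of Theorem 2

**(i)** We follow one sequence of guesses in Algorithm 1. The word "heavy" refers throughout to the original mixture. Suppose that a stage receives exact samples from a sub-mixture containing a heavy component, and denote its weights by $w_i$. We work in the coordinates of step 1.

*Step 1.* Let $\widehat w_i$ be the frequencies of the components among the $n$ observations. Let $\bar\mu$ and $B$ be the mean and covariance of $\sum_i\widehat w_i\delta_{\mu_i}$. Condition on the labels and normalize for a moment so that $\Sigma+B=I$. The empirical mean and covariance then differ from $\bar\mu$ and $I$ by $O(d^2/n)$ in expected squared Euclidean and Frobenius norm. Together with the inequalities of Markov and Chernoff, this shows that with probability $1-O(\omega)$, in the coordinates of step 1,
$$\|\Sigma+B-I\|_F\le\omega^2,\quad|\bar\mu|_2\le1,\quad\widehat w_i\le w_i/\omega^2\ \text{ for all }i,\quad\widehat w_i\ge2^{-J-1}\ \text{ for heavy }i.\tag{12}$$
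In particular $\Sigma,B\preceq2I$ and $\widehat w_i|\mu_i-\bar\mu|_2^2\le2$. So means with $\widehat w_i>0$ have norm less than $4\sqrt n$, and heavy means have norm at most $\bar k$.

*Truncations.* One of the $\bar k$ shells $(2j-1)R\le|x|_2<(2j+1)R$ contains no mean; take this $j$. In both truncations $R$ is at least $1/\omega$ times the square root of the dimension. Hence an observation is on the same side of the sphere as its mean, except with probability $e^{-1/(C\omega^2)}$. The resulting sub-mixture contains all means of norm less than $R$, and it is in bounded position after division by $2\bar kR$.

*Steps 2–4.* The first truncation keeps every component with $\widehat w_i>0$ and only increases its weight. By (12), $v^TBv\le\omega^5$ for unit $v\perp U$. Let $\Pi$ be the projector on $U$. Since $B$ has rank less than $k$,
$$\|B-\Pi B\Pi\|_F\le2\|(I-\Pi)B\|_F\le2\sqrt{2k\omega^5}\le\omega^2.$$
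With (12) this gives $\|\Sigma-\Sigma_U\oplus I_{U^\perp}\|_F\le2\omega^2$, where $\Sigma_U$ is the compression of $\Sigma$ to $U$. So the correct guess in step 3 has $\|\widehat\Sigma-\Sigma\|_F\le3\omega^2$.

If $\widehat\Sigma\succeq\omega I$, then $\Sigma\succeq\frac\omega2I$, and the relative error in (i) is at most $6\omega\le\eta$. That error is invariant under changes of coordinates, so in this case we are done.

*Step 5.* Otherwise $v^T\Sigma v\le2\omega$, and $v^TBv\ge1/2$ by (12). Fix a heavy mean. Some other mean differs from it by at least $1/2$ along $v$. Within distance $1/2$ of the projection of the heavy mean there is therefore an open interval of length $1/(2\bar k)$ which contains no projected mean and has projected means on both sides.

Thus one of the thresholds $t$ splits the components and is at distance at least $1/(8\bar k)$ from every projected mean. The cut misplaces an observation with probability at most $2e^{-1/(256\bar k^2\omega)}$. Choose a side containing a heavy component; if both do, choose the one with fewer of them. Either the number of heavy components is at least halved, or a light component is removed. This can happen at most $2J$ times, so some stage among the first $2J+1$ has $\widehat\Sigma\succeq\omega I$.

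*Cost and probability.* Each stage makes at most $\omega^{-J^C}$ guesses, so the whole search has $\omega^{-J^C}$ nodes. Along the chosen sequence, the cuts and truncations retain an observation with probability at least $2^{-J-1}$. We give every node the corresponding budget $d^{O(J)}\omega^{-J^C}$, and abandon it if the budget is exceeded or a step is undefined.

For $C_0$ large, this budget times $Je^{-1/(256\bar k^2\omega)}$ is as small as we wish. With probability at least $0.99$, no observation is then misplaced along the chosen sequence, so its samples can be coupled with exact samples from the sub-mixtures. The other failure events have total probability $O(J\omega)\le0.01$.

Finally, $(\ln 2d)^m\le2d\cdot m!$ for every integer $m\ge1$. The total cost is therefore $d^{O(J)}\eta^{-J^C}$, and $xy\le x^2+y^2$ puts it in the stated form.

**(ii)** Let $N_0=(\bar k/\varepsilon)^{O(J^2)}$ be the cost in Theorem A for $\bar k$ components, dimension $\bar k$ and accuracy $\varepsilon/20$. Run (i) with $\eta=(\varepsilon/(\bar kN_0))^C$. For each positive definite candidate $\widehat\Sigma$, proceed as follows.

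Transform the data by $\widehat\Sigma^{-1/2}$. As in [16], let $V$ be spanned by the $\min(d,\bar k)$ leading eigenvectors of the empirical second moment matrix of $(d/\eta)^C$ observations. Run Theorem A a constant number of times on fresh observations projected onto $V$. Extend each output by $\mathcal N(0,I_{V^\perp})$ and transform it back.

Consider the correct candidate, for which the transformed covariance satisfies $\|\Sigma-I\|_F\le2\eta$. The second moment matrix equals $\sum_i\widehat w_i\bar x_i\bar x_i^T+W$, where $\bar x_i$ are the sample means of the components and $W$ is the pooled covariance. With probability at least $0.99$ we have $\|W-I\|_{\rm op}\le3\eta$, and every component with $w_i\ge\sqrt\eta$ has $\widehat w_i\ge\sqrt\eta/2$ and $|\bar x_i-\mu_i|_2\le\eta^{1/4}$.

The first summand has rank at most $k$, so $\widehat w_i(v^T\bar x_i)^2\le6\eta$ for unit $v\perp V$. Hence all means of weight at least $\sqrt\eta$ lie within $5\eta^{1/4}$ of $V$. By Pinsker's inequality, the transformed mixture is within total variation distance $O(k\eta^{1/4})$ of
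$$\Big(\sum_iw_i\,\mathcal N(\Pi_V\mu_i,I_V)\Big)\otimes\mathcal N(0,I_{V^\perp}).$$
This distance is much smaller than $\varepsilon/N_0$. The guarantee of Theorem A therefore applies to the projected data, and with probability at least $0.98$ one of the resulting hypotheses is within $\varepsilon/10$ of $P$.

All hypotheses are explicit Gaussian mixtures, so they can be sampled and evaluated. The Scheffé tournament [7, Chapter 6] selects, with probability at least $0.99$, a hypothesis whose error is at most nine times the smallest error plus $\varepsilon/10$. Its cost is polynomial in $1/\varepsilon$ and in the number and size of the hypotheses. The selected mixture is within $\varepsilon$ of $P$, and the total cost is $d^{O(J)}+\varepsilon^{-J^{O(1)}}$. $\square$
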